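\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[marginratio=1:1,totalwidth=15.75cm,totalheight=22.275cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Ein}{\operatorname{Ein}}

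\begin{document}

\title[Bounded components of the set of unbounded orbits]{Bounded components of the set of unbounded orbits of an entire function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the set of points with unbounded orbits under a transcendental entire function can have bounded connected components. So Eremenko's conjecture remains false when orbits are only required to be unbounded, instead of tending to infinity.

More precisely, let $Y$ be a non-separating plane continuum, let $y$ be an accessible point of its boundary, and let $\rho>1$. We construct an entire function of order $\rho$ and a homeomorphic copy of $Y$ in which $y$ is a repelling fixed point, all other points escape, and each component of $Y\setminus\{y\}$ is a component of the set of points with unbounded orbits. For these functions, bounded components occur arbitrarily close to every point of the Julia set.
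\end{abstract}

\maketitle

\section{Introduction}

For a polynomial of degree at least two, every unbounded orbit tends to infinity, and the points with such orbits form a single unbounded domain. For a transcendental entire function $f$, one has to distinguish between the \emph{escaping set}
\[ I(f)=\bigl\{z\in\C\colon f^n(z)\to\infty\text{ as }n\to\infty\bigr\} \]
and the larger set
\[ I^+(f)=\Bigl\{z\in\C\colon \sup_{n\geq0}\lvert f^n(z)\rvert=\infty\Bigr\}. \]
Their difference is called the \emph{bungee set}, and we write $K(f)=\C\setminus I^+(f)$ for the set of points with bounded orbits. All of these sets are completely invariant. We refer to \cite{Ber93} for background on the Julia set $J(f)$, and to \cite{BR25} for a survey on $I(f)$.

In 1989, Eremenko \cite{Ere89} proved that the closure of $I(f)$ has no bounded components, and suggested that the same should be true of $I(f)$ itself. This is \emph{Eremenko's conjecture}. Rippon and Stallard showed that $I(f)$ always has an unbounded component \cite{RS05} and that $I(f)\cup\{\infty\}$ is connected \cite{RS11}. The conjecture holds for functions with bounded postsingular set \cite{Rem07} and for functions of finite order with bounded singular set \cite{RRRS11}. In general it is false, as was shown by Mart\'i-Pete, Rempe and Waterman \cite{MRW25}.

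Our subject is the corresponding question for the larger set, where a connecting set is allowed to pass through bungee points.

\begin{question}\label{qu:main}
Let $f$ be a transcendental entire function. Is every connected component of $I^+(f)$ unbounded?
\end{question}

The connectedness properties of $I^+(f)$ were investigated by Osborne, Rippon and Stallard \cite{ORS17}. They proved that $I^+(f)\cup\{\infty\}$ is always connected, and that $I^+(f)$ either is connected or has infinitely many unbounded components. They also showed that $I^+(f)$ is connected whenever some orbit of the minimum modulus function of $f$ tends to infinity, which is the case for all functions of order less than $1/2$.

The counterexamples of \cite{MRW25} do not decide Question~\ref{qu:main}. There, the bounded component of $I(f)$ is attached to a ray whose points all have unbounded orbits, and it is cut off from infinity by bungee points on this ray. In the recent variant \cite[Theorem~2.4]{MRW26}, the relevant component of $I^+(f)$ is determined explicitly, and it is a half-strip. To our knowledge, the question has remained open. We show that the answer is negative, even for functions of finite order.

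\begin{thm}[Bounded components]\label{thm:main}
For every $\rho\in(1,\infty)$, there is a transcendental entire function $f$ of order $\rho$ such that $I^+(f)$ has a bounded connected component.
\end{thm}

There is considerable freedom in the shape of this component. A continuum $Y\subseteq\C$ is \emph{full} if $\C\setminus Y$ is connected. A point $y\in\partial Y$ is \emph{accessible} if it is an endpoint of an arc that otherwise lies in $\C\setminus Y$.

\begin{thm}[Realising punctured continua]\label{thm:shapes}
Let $\rho\in(1,\infty)$, let $Y\subseteq\C$ be a full continuum with more than one point, and let $y\in\partial Y$ be accessible. Then there exist a transcendental entire function $f$ of order $\rho$ and a topological embedding $\theta\colon Y\to\C$ such that
\begin{enumerate}[(a)]
\item $\theta(y)$ is a repelling fixed point of $f$;
\item $\theta(Y\setminus\{y\})\subseteq I(f)$;
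\item every connected component of $\theta(Y\setminus\{y\})$ is a connected component of $I^+(f)$.
\end{enumerate}
\end{thm}

\begin{ex}\label{ex:arc}
If $Y=[0,1]$ and $y=0$, then $I^+(f)$ has a component that is a bounded half-open arc. If $Y$ is the cone over a Cantor set and $y$ is its vertex, then we obtain uncountably many such components with a common limit point.
\end{ex}

\begin{rmk}
By (b), the sets in (c) are also components of $I(f)$. So our functions violate the original conjecture as well; the examples in \cite{MRW25} have infinite order.
\end{rmk}

Bounded components are not confined to one part of the plane.

\begin{cor}[Density of bounded components]\label{cor:dense}
The function in Theorem~\ref{thm:shapes} can be chosen so that every open set that meets $J(f)$ contains a connected component of $I^+(f)$.
\end{cor}

\begin{rmk}
By the result of \cite{ORS17} quoted above, Theorem~\ref{thm:main} is false for $\rho<1/2$. We do not settle the range $1/2\leq\rho\leq1$. For our functions, $(f(z)-f(0))/z$ has the two asymptotic values $0$ and $4$, so the Denjoy--Carleman--Ahlfors theorem prevents the construction from reaching orders below $1$. We also do not know whether $I^+(f)$ can have a \emph{compact} component.
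\end{rmk}

\subsection*{Idea of the proof}
Our construction resembles that of Evdoridou, Mart\'i-Pete and Rempe \cite{EMR26}. They start from a holomorphic model that maps a sequence of compact sets $X_n$ to one another, and realise it up to conjugacy. At each stage of their approximation, an auxiliary set near $X_n$ is sent into an attracting disc, and the preimages of these sets accumulate on the realised copy of $\partial X_0$.

Their theorems require the sets $X_n$ to be pairwise disjoint and to tend to infinity uniformly, so none of the points has a bounded orbit. We let all of the sets share one point. Our model is $z\mapsto4z$, acting on $X_n=4^nB$, where $B$ is a copy of $Y$ with $y$ at the origin. Since this model is expanding, the conjugacy can be obtained directly, and we do not invoke the theorems of \cite{EMR26}.

The auxiliary sets are unbounded, and shaped like tuning forks. The prongs enclose $B$ more and more tightly and reach closer and closer to the origin. No fork contains the origin, so the model eventually carries each of them far away, where we are free to send it into a region of bounded orbits. In the limit, the forks pinch $B$ off at the fixed point. Unbounded curves in an attracting basin were used as barriers in \cite{MRW25}, as was an expanding affine map that carries sets to a place where the function can still be modified. The use of approximation in this field goes back to \cite{EL87}.

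To keep the order finite, we let the handles of all forks run into the right half-plane, where an exponential term dominates the errors of approximation. The approximation itself combines classical pole shifting (see \cite{Gai87}) with iteration of a polynomial having superattracting fixed points; the latter device also appears in \cite{FHLT26}.

\subsection*{Notation}
The open and closed discs of radius $r$ around $z$ are $D(z,r)$ and $\overline{D}(z,r)$. Distances are Euclidean, and $\Log$ is the principal logarithm. For $z_0\in\C$ and $r>0$, we use the closed half-strip
\[ \Pi(z_0,r)=\{z\in\C\colon \re z\geq\re z_0-r,\ \lvert\im z-\im z_0\rvert\leq r\}. \]
The \emph{order} of $f$ is $\limsup_{r\to\infty}\log\log M(r,f)/\log r$, where $M(r,f)$ is the maximum modulus.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects some classical facts. The model is set up in Section~\ref{sec:model} and approximated by an entire function in Section~\ref{sec:approx}. In Section~\ref{sec:barriers} we construct the conjugacy and the barriers. Theorems~\ref{thm:main} and~\ref{thm:shapes} are proved in Section~\ref{sec:proofs}, and Corollary~\ref{cor:dense} in Section~\ref{sec:dense}.

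\section{Preliminaries}\label{sec:prelim}

We use Runge's theorem in its basic form \cite{Gai87}: a function holomorphic near a compact set with connected complement is a uniform limit of polynomials on that set. From plane topology we need the Schoenflies theorem and Janiszewski's theorem \cite{Pom92}. The latter says that if two compact subsets of $\Ch$ have connected intersection, and neither separates two given points, then their union does not separate these points.

We also need the asymptotics of two special functions; see \cite[Theorem~1.4]{Pod99} and \cite[\S6.2 and \S6.12]{DLMF}.

\begin{lem}[Two entire functions]\label{lem:special}
\leavevmode
\begin{enumerate}[(a)]
\item Let $\rho>1$. The Mittag-Leffler function $\mathcal{M}(w)=\sum_{k\geq0}w^k/\Gamma(1+k/\rho)$ has order $\rho$. If $\pi/(2\rho)<\mu\leq\pi$, then
\[ \mathcal{M}(w)=-\frac{1}{\Gamma(1-1/\rho)\,w}+O(\lvert w\rvert^{-2}) \]
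as $w\to\infty$, uniformly for $\mu\leq\lvert\arg w\rvert\leq\pi$.
\item The function $\Ein(w)=\int_0^w(1-e^{-\zeta})\zeta^{-1}\,d\zeta$ has order $1$. For a certain constant $c$,
\[ \Ein(w)=\Log w+c+O\bigl(\lvert e^{-w}\rvert/\lvert w\rvert\bigr) \]
as $w\to\infty$, uniformly for $\lvert\arg w\rvert<\pi$.
\end{enumerate}
\end{lem}

The next lemma serves to sharpen approximations of the values $0$ and $1$.

\begin{lem}[A sharpening polynomial]\label{lem:Q}
The polynomial $Q(w)=3w^2-2w^3$ satisfies $Q(1-w)=1-Q(w)$. For $k\geq1$, its $k$-th iterate satisfies
\begin{enumerate}[(a)]
\item $\lvert Q^k(w)\rvert\leq2^{1-2^k}\lvert w\rvert$ when $\lvert w\rvert\leq1/8$;
\item $\lvert Q^k(w)\rvert\leq\lvert w\rvert\,\bigl(3\max(1,\lvert w\rvert)\bigr)^{3^k}$ for all $w\in\C$.
\end{enumerate}
\end{lem}
\begin{proof}
The identity is checked by expanding. For $\lvert w\rvert\leq1/8$ we have $\lvert Q(w)\rvert\leq4\lvert w\rvert^2$. Hence $4\lvert Q^k(w)\rvert\leq(4\lvert w\rvert)^{2^k}$, which gives (a). The polynomial $Q^k$ has degree $3^k$ and no constant term. By induction, the absolute values of its coefficients sum to at most $5^{(3^k-1)/2}\leq3^{3^k}$. This gives (b).
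\end{proof}

\begin{lem}[Persistence of separation]\label{lem:separation}
Let $\lambda_0,\lambda_1\colon\R\to\C$ be continuous, with real parts tending to $+\infty$ as $\lvert s\rvert\to\infty$, and let $\lambda_0$ be injective. Suppose that $p$ and $q$ are in different components of $\C\setminus\lambda_0(\R)$, and that none of the segments $[\lambda_0(s),\lambda_1(s)]$ contains $p$ or $q$. Then $p$ and $q$ are in different components of $\C\setminus\lambda_1(\R)$.
\end{lem}
\begin{proof}
After adding $\infty$, both curves are loops in $\Ch\setminus\{p,q\}$, and linear interpolation is a homotopy between them there. The first is a Jordan curve separating $p$ from $q$, so neither loop is null-homotopic. Hence the second loop meets every arc from $p$ to $q$, because the complement of an arc in $\Ch$ is simply connected.
\end{proof}

\section{The model}\label{sec:model}

For the rest of the paper, $\rho$, $Y$ and $y$ are as in Theorem~\ref{thm:shapes}. Fix $\beta$ with $0<\beta<\pi/2-\pi/(2\rho)$, and set
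\[ \omega=\frac{\pi}{2}+\frac{\beta}{2}<3,\qquad m=\frac12\tan\frac{\beta}{2}<\frac12,\qquad \eta=\min\Bigl(\frac1{100},\sin\frac\beta2\Bigr). \]
We use the closed sectors
\[ S=\{re^{i\varphi}\colon r\geq0,\ 0\leq\varphi\leq\omega\},\qquad
\Delta=\{re^{i\varphi}\colon r\geq0,\ \lvert\varphi+\omega\rvert\leq\beta/2\}, \]
and the neighbourhood $V=\{z\colon\dist(z,S)\leq10\}$ of $S$. The model dynamics will take place in $V$, while a region shaped like $\Delta$ will consist of points with bounded orbits.

Consider the curve
\[ \gamma(p)=\begin{cases} ip-mp(2-p)&\text{if }0\leq p\leq1,\\ i-m+(p-1)&\text{if }p\geq1.\end{cases} \]
It starts at $0$, runs through the open left half-plane to $i-m$, and then continues horizontally to the right. As $p$ increases through $(0,\infty)$, the argument of $\gamma(p)$ decreases strictly from $\omega$ to $0$. So $(c,p)\mapsto c\gamma(p)$ is a homeomorphism from $(0,\infty)^2$ onto $\interior(S)$. Define
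\[ W=\{c\gamma(p)\colon1<c<2,\ p>0\},\qquad W_0=\{c\gamma(p)\colon1<c<2,\ 0<p<1\}. \]
Then
\begin{equation}\label{eqn:disjoint}
\text{the domains }4^nW,\ n\in\Z,\text{ are pairwise disjoint subsets of }S.
\end{equation}
Moreover, $0<\im z<2$ on $W$. The set $W_0$ is a Jordan domain in the left half-plane with $0\in\partial W_0$, and $W_0\subseteq D(0,5/2)$.

\begin{lem}[Placing the continuum]\label{lem:place}
There is a homeomorphism of $\C$ that maps $y$ to $0$ and $Y\setminus\{y\}$ into $W_0$.
\end{lem}
\begin{proof}
Since $Y$ is full and $y$ is accessible, there is an arc in $\Ch$ from $y$ to $\infty$ that meets $Y$ only at $y$. Thicken this arc, with the width tending to zero at $y$. We obtain a closed Jordan domain in $\Ch$ that contains $\infty$ in its interior and meets $Y$ only at its boundary point $y$. The complement is a bounded Jordan domain containing $Y\setminus\{y\}$. By the Schoenflies theorem, a homeomorphism of $\C$ takes this domain to $W_0$ and $y$ to $0$.
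\end{proof}

Let $B$ be the image of $Y$ under this homeomorphism. Thus $B$ is a full continuum with $0\in B\subseteq W_0\cup\{0\}$. We now define the forks.

\begin{lem}[Forks]\label{lem:forks}
There are closed sets $(P_k)_{k=1}^\infty$ with the following properties.
\begin{enumerate}[(a)]
\item $\partial P_k$ is a simple curve, made up of a compact arc in the open left half-plane and two horizontal half-lines that run to the right from the endpoints of this arc. The imaginary parts of the half-lines are dyadic rational multiples of $2\pi$.
\item $P_k$ is the closure of the side of this curve that contains the far right part of the strip between the half-lines.
\item $P_k\subseteq\interior(P_{k+1})$ for all $k$, and $\bigcup_kP_k=W\setminus B$.
\end{enumerate}
\end{lem}
\begin{proof}
The set $\Omega=W_0\setminus B$ is connected by Janiszewski's theorem, and it is simply connected because its complement is connected. The open segment $\ell=\{c\gamma(1)\colon1<c<2\}$ is a free boundary arc of $\Omega$. Map $\Omega$ conformally onto the upper half of the unit disc, in such a way that $\ell$ corresponds to $(-1,1)$.

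Choose strictly increasing sequences of positive numbers $a_k,b_k\to1$ such that the points of $\ell$ corresponding to $-a_k$ and $b_k$ have imaginary parts that are dyadic rational multiples of $2\pi$. The closed upper half-discs with diameters $[-a_k,b_k]$ correspond to compact sets that exhaust $\Omega\cup\ell$. Let $P_k$ consist of the $k$-th of these sets, together with all horizontal half-lines running to the right from its points on $\ell$.
\end{proof}

At stage $j\geq1$, the fork $P_{3j}$ will be sent to bounded orbits, the function will be modified within $P_{3j+1}$, and this modification will be fenced in by the curve
\[ \Lambda_j=\partial P_{3j+2}. \]
Far to the right, the forks are half-strips whose sides lie at distinct heights. Hence
\begin{equation}\label{eqn:dj}
d_j=\dist\bigl(\Lambda_j,\ P_{3j+1}\cup(\C\setminus P_{3j+3})\bigr)>0.
\end{equation}

\section{Approximation of the model}\label{sec:approx}

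We first construct a function of order $\rho$ that is close to $4z$ on $V$ and almost constant on a sector. Errors are measured relative to an exponential function.

\begin{lem}[The initial function]\label{lem:base}
There exist $h>0$, a point $t\in\C$ with $\lvert t\rvert\geq10$, and an entire function $g$ of order $\rho$ such that the following hold, where
\[ E(z)=e^{z-h}\qquad\text{and}\qquad T=\overline{D}(t,10)+\Delta. \]
\begin{enumerate}[(a)]
\item $\lvert E(z)\rvert\leq\eta$ when $\re z\leq10$.
\item $\lvert g(z)-4z\rvert\leq\frac{\eta}{2}(1+\lvert E(z)\rvert)$ for $z\in V$.
\item $T$ lies in the open lower half-plane, and $\lvert E\rvert\leq1$ and $\lvert g-t\rvert\leq\eta$ on $T$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Sigma^\pm=\{z\neq0\colon0<\pm\arg z\leq\pi/2+\beta\}$, and define
\[ F(z)=\Gamma(1-1/\rho)\int_0^z\mathcal{M}(-w)\,dw. \]
Since $\pi/2-\beta>\pi/(2\rho)$, Lemma~\ref{lem:special}(a) shows that $F'(z)=1/z+O(\lvert z\rvert^{-2})$ for $\lvert\arg z\rvert\leq\pi/2+\beta$. Integrating along rays and circular arcs, we see that $F(z)=\Log z+c_1+O(1/\lvert z\rvert)$ in this sector, for some constant $c_1$.

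On $\Sigma^\pm$ we have $\Log z-\Log(-z)=\pm\pi i$. So, by Lemma~\ref{lem:special}(b), there is a constant $c_2$ such that
\[ \sigma_0(z)=\frac{F(z)-\Ein(-z/3)+c_2}{2\pi i} \]
differs from $1$ on $\Sigma^+$, and from $0$ on $\Sigma^-$, by $O\bigl((1+\lvert e^{z/3}\rvert)/\lvert z\rvert\bigr)$. The function $\sigma=Q\circ\sigma_0$ has order $\rho$, and for $\lvert\zeta\rvert\geq1$,
\begin{equation}\label{eqn:sigma}
\lvert\sigma(\zeta)-1\rvert\leq C\frac{1+\lvert e^\zeta\rvert}{\lvert\zeta\rvert^2}\ \text{ on }\Sigma^+,\qquad
\lvert\sigma(\zeta)\rvert\leq C\frac{1+\lvert e^\zeta\rvert}{\lvert\zeta\rvert^2}\ \text{ on }\Sigma^-.
\end{equation}

For large $H>0$, set $a=He^{i\omega}$, $h=-\re a$, $t=2He^{-i\omega}-a$ and
\[ g(z)=t+(4z-t)\,\sigma(z+a). \]
Then $g$ has order $\rho$, and $\lvert E(z)\rvert=\lvert e^{z+a}\rvert$. If $H$ is large enough, then (a) holds, $\lvert t\rvert\geq10$, $T$ is in the lower half-plane, and
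\[ V+a\subseteq\Sigma^+\cap\{\im\zeta\geq H/2\},\qquad
T+a\subseteq\Sigma^-\cap\{\im\zeta\leq-H/2,\ \re\zeta\leq0\}. \]
In particular, $\lvert E\rvert\leq1$ on $T$. For $z\in V\cup T$ and $\zeta=z+a$, we have $\lvert\zeta\rvert\geq H/2$ and $\lvert4z-t\rvert\leq4\lvert\zeta\rvert+7H\leq18\lvert\zeta\rvert$. By \eqref{eqn:sigma}, both $\lvert g(z)-4z\rvert$ on $V$ and $\lvert g(z)-t\rvert$ on $T$ are at most $36C(1+\lvert E(z)\rvert)/H$. So (b) and (c) hold for large $H$.
\end{proof}

From now on, $h$, $t$, $g$, $E$ and $T$ are fixed. The next lemma provides an entire substitute for the characteristic function of a large copy of a fork.

\begin{lem}[Entire cut-off functions]\label{lem:cutoff}
Let $P=P_l$ and $P'=P_{l+1}$ for some $l\geq1$, and let $\eps>0$. For all sufficiently large $R$, there is an entire function $\chi$ such that
\begin{enumerate}[(a)]
\item $(1+\lvert z\rvert)\lvert\chi(z)\rvert\leq\eps(1+\lvert E(z)\rvert)$ for $z\notin RP'$;
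\item $(1+\lvert z\rvert)\lvert\chi(z)-1\rvert\leq\eps(1+\lvert E(z)\rvert)$ for $z\in RP$;
\item $\lvert\chi(z)\rvert\leq2\eps e^{\lvert z\rvert}$ for all $z\in\C$.
\end{enumerate}
\end{lem}
\begin{proof}
We write $C$ for positive constants that do not depend on $R$ or on the point considered. Let
\[ K_0=\{u\colon\re u\leq1\}\setminus\interior(P'),\qquad K_1=\{u\in P\colon\re u\leq1\}. \]
Then $K_0\cup\{\infty\}$ and $K_1$ are disjoint compact subsets of $\Ch$. The complement of their union is $\{\re u>1\}\cup(\interior(P')\setminus P)$. This is a union of two intersecting connected sets, and hence connected.

Apply Runge's theorem in the coordinate $1/(2-u)$. We obtain a polynomial $q$ such that $q(1/(2-u))$ is within $1/32$ of $0$ on $K_0\cup\{\infty\}$, and within $1/32$ of $1$ on $K_1$. After subtracting a constant, we have $q(0)=0$, and the errors are at most $1/16$.

For $A>0$, the function $w_A(u)=(1-e^{-A(2-u)})/(2-u)$ is entire, and differs from $1/(2-u)$ by at most $e^{-A}$ when $\re u\leq1$. Fix $A$ so large that $\chi_0=q\circ w_A$ satisfies
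\begin{equation}\label{eqn:chi0}
\lvert\chi_0\rvert\leq1/8\ \text{ on }K_0\qquad\text{and}\qquad\lvert\chi_0-1\rvert\leq1/8\ \text{ on }K_1.
\end{equation}
Write $u_+=\max(\re u,0)$. Since $q(0)=0$, we also have
\begin{equation}\label{eqn:chi0growth}
\lvert\chi_0(u)\rvert\leq\frac{Ce^{Cu_+}}{1+\lvert u\rvert}\qquad\text{for all }u\in\C.
\end{equation}

For large $R$, let $k$ be minimal with $2^k\geq(\log R)^2$, so that $3^k\leq4(\log R)^4$. Define
\[ \chi(z)=Q^k(\chi_0(u)),\qquad\text{where }u=z/R. \]
Note that $1+\lvert z\rvert\leq R(1+\lvert u\rvert)$. By \eqref{eqn:chi0}, \eqref{eqn:chi0growth} and Lemma~\ref{lem:Q}(a), the quantity $(1+\lvert z\rvert)\lvert\chi(z)\rvert$ is at most $CR\,2^{-(\log R)^2}$ for $u\in K_0$. Since $K_1$ is compact and $1-\chi(z)=Q^k(1-\chi_0(u))$, the same bound holds for $(1+\lvert z\rvert)\lvert\chi(z)-1\rvert$ when $u\in K_1$. This bound tends to zero as $R\to\infty$, which proves (a) and (b) for $\re z\leq R$.

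By Lemma~\ref{lem:Q}(b) and \eqref{eqn:chi0growth},
\begin{equation}\label{eqn:chigrowth}
(1+\lvert z\rvert)\lvert\chi(z)\rvert\leq CR\exp\bigl(C(\log R)^4(1+u_+)\bigr)\qquad\text{for all }z\in\C.
\end{equation}
If $\re z\geq R$, then $1+u_+\leq2\re z/R$. So, for large $R$, the right-hand side of \eqref{eqn:chigrowth} is at most $e^{(\re z)/2}\leq\eps\lvert E(z)\rvert/2$. If also $z\in RP$, then $\lvert\im z\rvert\leq2R$, and hence $1+\lvert z\rvert\leq\eps\lvert E(z)\rvert/2$. This completes the proof of (a) and (b).

Outside $RP'$, (c) follows from (a). Since $P'$ is closed and does not contain $0$, we have $\lvert z\rvert\geq R/C$ on $RP'$. There $1+u_+\leq C\lvert z\rvert/R$, and (c) follows from \eqref{eqn:chigrowth} for large $R$.
\end{proof}

Choose integers $0<n_1<n_2<\cdots$ so large that, for each $j\geq1$,
\begin{equation}\label{eqn:nj}
4^{n_j}d_j\geq10,\qquad\text{the half-lines of }4^{n_j}\Lambda_j\text{ have imaginary parts in }2\pi\Z,
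\end{equation}
and Lemma~\ref{lem:cutoff} applies with $l=3j$, $R=4^{n_j}$ and $\eps=2^{-j-1}\eta/(\lvert t\rvert+4)$. Let $\chi_j$ be the resulting function. Set
\[ N_j=4^{n_j}P_{3j+1}\qquad\text{and}\qquad N=\bigcup_{j=1}^\infty N_j. \]
By \eqref{eqn:disjoint}, the sets $N_j$ are pairwise disjoint. We define
\begin{equation}\label{eqn:f}
f(z)=E(z)+g(z)+(t-4z)\sum_{j=1}^\infty\chi_j(z).
\end{equation}

\begin{prop}[Properties of $f$]\label{prop:f}
The function $f$ is entire and has order $\rho$. Moreover,
\begin{enumerate}[(a)]
\item $\lvert f(z)-4z-E(z)\rvert\leq\eta(1+\lvert E(z)\rvert)$ for $z\in V\setminus N$;
\item $\lvert f(z)-t-E(z)\rvert\leq\eta(1+\lvert E(z)\rvert)$ for $z\in4^{n_j}P_{3j}$ and $j\geq1$;
\item $T\subseteq K(f)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:cutoff}(c), the series converges locally uniformly and $f-g$ has order at most $1$. As $g$ has order $\rho>1$, so does $f$.

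We have $\lvert t-4z\rvert\leq(\lvert t\rvert+4)(1+\lvert z\rvert)$. So, by Lemma~\ref{lem:cutoff}(a) and (b), the last term in \eqref{eqn:f} is within $\frac\eta2(1+\lvert E(z)\rvert)$ of $0$ outside $N$, and within the same distance of $t-4z$ on $4^{n_j}P_{3j}\subseteq V$. Together with Lemma~\ref{lem:base}(b), this gives (a) and (b).

The set $T$ is disjoint from $N$, so Lemma~\ref{lem:base}(c) gives $\lvert f-t\rvert\leq1+2\eta$ on $T$. Hence $f(T)\subseteq D(t,2)\subseteq T$, which proves (c).
\end{proof}

\section{Conjugacy and barriers}\label{sec:barriers}

Let $L=\{z\in V\setminus N\colon\re z\leq10\}$. By Proposition~\ref{prop:f}(a) and Lemma~\ref{lem:base}(a),
\begin{equation}\label{eqn:linear}
\lvert f(z)-4z\rvert\leq1/10\qquad\text{for }z\in L.
\end{equation}
Summing a geometric series, we deduce that
\begin{equation}\label{eqn:orbit}
\bigl\lvert4^{-n}f^n(z)-4^{-k}f^k(z)\bigr\rvert\leq4^{-k}/30\qquad\text{if }f^i(z)\in L\text{ for }k\leq i<n.
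\end{equation}

Next we note that
\begin{equation}\label{eqn:room}
D(4^nb,10)\subseteq L\qquad\text{for all }b\in B\text{ and }n\geq0.
\end{equation}
Indeed, $4^nb\in S$ and $\re(4^nb)\leq0$. For each $j$, the point $4^{n-n_j}b$ lies outside $P_{3j+3}$; this follows from Lemma~\ref{lem:forks}(c) if $n=n_j$, and from \eqref{eqn:disjoint} otherwise. A segment from this point to $P_{3j+1}$ must cross $\Lambda_j$. So $\dist(4^nb,N_j)\geq4^{n_j}d_j\geq10$.

\begin{prop}[Realising the model]\label{prop:theta}
For each $b\in B$, there is a unique point $\theta(b)$ such that $\lvert f^n(\theta(b))-4^nb\rvert\leq1$ for all $n\geq0$. It satisfies
\begin{equation}\label{eqn:shadow}
\lvert f^n(\theta(b))-4^nb\rvert\leq1/30\qquad\text{for all }n\geq0.
\end{equation}
The map $\theta\colon B\to\C$ is an embedding, and $\theta(0)$ is a repelling fixed point of $f$.
\end{prop}
\begin{proof}
Let $D_n=\overline{D}(4^nb,1)$. By \eqref{eqn:linear}, \eqref{eqn:room} and Rouch\'e's theorem, $f(D_n)\supseteq D_{n+1}$. So, by compactness, there is a point $z$ with $f^n(z)\in D_n$ for all $n$. By Cauchy's estimate, $\lvert f'-4\rvert\leq1/10$ on $D_n$. Thus $f$ expands distances on each $D_n$ by a factor of at least $3$, and $z$ is unique.

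We have $4^{-n}f^n(z)\to b$. This shows that $\theta$ is injective, and letting $n\to\infty$ in \eqref{eqn:orbit} gives \eqref{eqn:shadow}. The map $\theta$ is bounded, and its graph is closed by uniqueness, so it is continuous. Finally, $f(\theta(0))$ also satisfies the condition defining $\theta(0)$. So $\theta(0)$ is fixed, and its multiplier has modulus greater than $3$.
\end{proof}

We will obtain barriers by pulling back curves that $f$ maps into $T$. The following lemma controls these pullbacks along the handles, where $f$ passes from linear to exponential behaviour.

\begin{lem}[Pulling back half-strips]\label{lem:strip}
Suppose that $\re z_0\leq0$, $\im z_0\in2\pi\Z$ and $\Pi(z_0,2)\subseteq V\setminus N$. Then $f$ is injective on $\Pi(z_0,1)$, and the image of the interior of $\Pi(z_0,1)$ contains $\Pi(4z_0,3)$.
\end{lem}
\begin{proof}
Write $z_0=x_0+iy_0$. On $\Pi(z_0,1)$ we have $\lvert\arg E\rvert\leq1$. Proposition~\ref{prop:f}(a) and Cauchy's estimate give
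\[ \re f'\geq4+\lvert E\rvert\cos1-\eta(1+e\lvert E\rvert)>0 \]
there. Since $\Pi(z_0,1)$ is convex, $f$ is injective on it.

On the upper side of $\Pi(z_0,1)$,
\[ \im f\geq4(y_0+1)+\lvert E\rvert\sin1-\eta(1+\lvert E\rvert)>4y_0+3. \]
In the same way, $\im f<4y_0-3$ on the lower side. On the left side, $\re f<4x_0-3$ by \eqref{eqn:linear}. Finally, $\re f(z)\to+\infty$ as $z\to\infty$ in $\Pi(z_0,1)$. The second claim follows by applying the argument principle to long rectangles.
\end{proof}

The next proposition is the key step. It says that the region where $f$ was modified at stage $j$ is separated by bounded orbits from the set that we are following.

\begin{prop}[Barriers]\label{prop:barrier}
Let $j\geq1$. No connected subset of $I^+(f)$ meets both $N_j$ and $f^{n_j}(\theta(B))$.
\end{prop}
\begin{proof}
Parametrise $\Lambda_j$ by a homeomorphism $\Lambda\colon\R\to\Lambda_j$, such that $\Lambda([-1,1])$ is the compact arc from Lemma~\ref{lem:forks}(a). We call a continuous curve $\lambda\colon\R\to\C$ \emph{$n$-admissible} if $\re\lambda(s)\to+\infty$ as $\lvert s\rvert\to\infty$, and
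\[ \lambda(s)\in\overline{D}(4^n\Lambda(s),3)\ \text{ for }\lvert s\rvert\leq1,\qquad
\lambda(s)\in\Pi(4^n\Lambda(\pm1),3)\ \text{ for }\pm s\geq1. \]
These discs and half-strips are convex, contain $4^n\Lambda(s)$, and lie in the set
\[ U_n=\{z\colon\dist(z,4^n\Lambda_j)<5\}. \]
By \eqref{eqn:dj} and \eqref{eqn:nj}, we have $U_n\subseteq4^n(P_{3j+3}\setminus P_{3j+1})$ for $n\geq n_j$. Hence, by \eqref{eqn:disjoint},
\begin{equation}\label{eqn:Un}
U_n\subseteq V\setminus N\qquad\text{for }n_j\leq n<n_{j+1}.
\end{equation}
We show by downward induction that $K(f)$ contains an $n$-admissible curve whenever $n_j\leq n\leq n_{j+1}$.

For $n=n_{j+1}$, take $\lambda(s)=4^n\Lambda(s)-i\omega$. This curve is $n$-admissible because $\omega<3$. It lies in $4^{n_{j+1}}P_{3(j+1)}$, so Proposition~\ref{prop:f}(b) applies on it. For $\lvert s\rvert\leq1$, we have $\re\lambda(s)<0$, and therefore $f(\lambda(s))\in D(t,1)\subseteq T$. On the two half-lines, $E=\lvert E\rvert e^{-i\omega}$ by \eqref{eqn:nj}. As $\eta\leq\sin(\beta/2)$, the closed disc of radius $\eta\lvert E\rvert$ around this value is contained in $\Delta$. So $f(\lambda(s))\in\overline{D}(t,\eta)+\Delta\subseteq T$ for $\lvert s\rvert\geq1$. By Proposition~\ref{prop:f}(c), $\lambda$ lies in $K(f)$.

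Now suppose that $n_j\leq n<n_{j+1}$ and that $\lambda$ is an $(n+1)$-admissible curve in $K(f)$. We define a curve $\tilde\lambda$ with $f\circ\tilde\lambda=\lambda$.

If $\lvert s\rvert\leq1$, then $\lambda(s)/4$ is within $3/4$ of $4^n\Lambda(s)$, so $\overline{D}(\lambda(s)/4,1)\subseteq L$ by \eqref{eqn:Un}. By \eqref{eqn:linear} and Rouch\'e's theorem, $\lambda(s)$ has exactly one preimage $\tilde\lambda(s)$ in this disc. It depends continuously on $s$ and is within $1/40$ of the centre. In particular,
\begin{equation}\label{eqn:close}
\lvert\tilde\lambda(s)-4^n\Lambda(s)\rvert<1.
\end{equation}
If $\pm s\geq1$, we apply Lemma~\ref{lem:strip} to $z_0=4^n\Lambda(\pm1)$, which is possible by \eqref{eqn:nj} and \eqref{eqn:Un}. Let $\tilde\lambda(s)$ be the unique preimage of $\lambda(s)$ in $\Pi(z_0,1)$. This also depends continuously on $s$, and tends to infinity with $\lambda(s)$. By \eqref{eqn:close}, the two definitions agree at $s=\pm1$. So $\tilde\lambda$ is an $n$-admissible curve in $K(f)$, and the induction is complete.

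Let $\lambda$ be an $n_j$-admissible curve in $K(f)$, let $p\in N_j$, and let $q\in f^{n_j}(\theta(B))$. By \eqref{eqn:shadow}, $q$ is within distance $1$ of $4^{n_j}B$, and $B$ is disjoint from $P_{3j+3}$. Hence, by \eqref{eqn:dj} and \eqref{eqn:nj}, the points $p$ and $q$ lie on different sides of $4^{n_j}\Lambda_j$, and both are outside $U_{n_j}$. Lemma~\ref{lem:separation} shows that $\lambda$ separates $p$ from $q$. As $\lambda$ is disjoint from $I^+(f)$, the proposition follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:shapes}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:shapes}]
We identify $Y$ with $B$, and $y$ with $0$, by Lemma~\ref{lem:place}. Let $f$ be given by \eqref{eqn:f}; it has order $\rho>0$ and is therefore transcendental. Let $\theta$ be as in Proposition~\ref{prop:theta}, and set $X=\theta(B)$ and $\alpha=\theta(0)$. Then (a) holds, and (b) follows from \eqref{eqn:shadow}.

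To prove (c), let $Z$ be a component of $I^+(f)$ that meets $X$. We claim that $Z\subseteq X$. Since $X$ is compact, $Z\cap X$ is closed in $Z$, so it is enough to show that it is also open in $Z$. For each $j$, the set $f^{n_j}(Z)$ is a connected subset of $I^+(f)$ that meets $f^{n_j}(X)$. So Proposition~\ref{prop:barrier} gives
\begin{equation}\label{eqn:avoid}
f^{n_j}(Z)\cap N_j=\emptyset\qquad\text{for all }j\geq1.
\end{equation}

Let $\theta(b)\in Z\cap X$. The fixed point $\alpha$ has a bounded orbit, so $b\neq0$ and hence $b\in W_0$. Choose $k\geq0$ so large that
\[ D=\overline{D}(b,4^{-k})\subseteq W_0. \]
By \eqref{eqn:shadow} and continuity, every $z\in Z$ sufficiently close to $\theta(b)$ satisfies
\begin{equation}\label{eqn:start}
\lvert f^n(z)-4^nb\rvert<1/2\qquad\text{for }0\leq n\leq k.
\end{equation}
We show that such a point $z$ belongs to $X$.

We first prove by induction that the whole orbit of $z$ lies in $L$. By \eqref{eqn:room} and \eqref{eqn:start}, $f^n(z)\in L$ for $n\leq k$. Let $n>k$, and suppose that $f^i(z)\in L$ for all $i<n$. By \eqref{eqn:orbit} and \eqref{eqn:start},
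\begin{equation}\label{eqn:inD}
4^{-n}f^n(z)\in D.
\end{equation}
So $f^n(z)$ lies in $4^nW_0$, which is contained in $V$ and in the left half-plane. By \eqref{eqn:disjoint}, this point can belong to $N_j$ only if $n=n_j$, and that is ruled out by \eqref{eqn:avoid}. Hence $f^n(z)\in L$.

It now follows from \eqref{eqn:orbit} and \eqref{eqn:inD} that $4^{-n}f^n(z)$ converges to some $b'\in D$, and that
\begin{equation}\label{eqn:bprime}
\lvert f^n(z)-4^nb'\rvert\leq1/30\qquad\text{for all }n\geq0.
\end{equation}
Suppose that $b'\notin B$. By Lemma~\ref{lem:forks}(c), $b'$ is then an interior point of some $P_l$. For all large $j$, we get $4^{-n_j}f^{n_j}(z)\in P_l\subseteq P_{3j+1}$. That is, $f^{n_j}(z)\in N_j$, contrary to \eqref{eqn:avoid}. So $b'\in B$, and $z=\theta(b')\in X$ by \eqref{eqn:bprime} and Proposition~\ref{prop:theta}.

This proves the claim, so $Z\subseteq X\setminus\{\alpha\}$. Since $X\setminus\{\alpha\}\subseteq I^+(f)$, every component of $X\setminus\{\alpha\}$ is a component of $I^+(f)$.
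\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:shapes} with $Y=[0,1]$ and $y=0$. Then $\theta((0,1])$ is a bounded component of $I^+(f)$.
\end{proof}

\section{Density of bounded components}\label{sec:dense}

We keep the notation of the previous section.

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
We use the following consequence of the complete invariance of $I^+(f)$. Let $U$ be a bounded domain, let $n\geq0$, and let $Z$ be a component of $I^+(f)$ that meets $f^n(U)$ but not $f^n(\partial U)$. Then $U$ contains a component of $I^+(f)$. Indeed, take $z\in U$ with $f^n(z)\in Z$. The component of $I^+(f)$ containing $z$ is mapped into $Z$ by $f^n$, so it does not meet $\partial U$.

By \eqref{eqn:linear} and \eqref{eqn:room}, we have $\lvert f(z)-4z\rvert\leq1/10$ on $D(0,10)$. Hence there is a branch $\psi\colon D(0,5)\to D(0,2)$ of $f^{-1}$ with $\lvert\psi'\rvert\leq1/3$ and $\psi(\alpha)=\alpha$. Since $X\subseteq D(0,3)$, the observation above applies to $U=\psi^n(D(0,4))$ and any component $Z$ of $X\setminus\{\alpha\}$. These domains shrink to $\alpha$. So every neighbourhood of $\alpha$ contains a component of $I^+(f)$.

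Next we check that $\alpha$ has infinitely many preimages. We have $\lvert\alpha-t\rvert\geq1$, and the solutions of $E(\zeta)=\alpha-t$ are spaced $2\pi$ apart on a vertical line. For large $j$, there is therefore a solution $\zeta$ with $\overline{D}(\zeta,1)\subseteq4^{n_j}P_{3j}$. On the boundary of this disc,
\[ \lvert E(z)-E(\zeta)\rvert\geq\lvert E(\zeta)\rvert/4>\eta(1+\lvert E(z)\rvert). \]
By Proposition~\ref{prop:f}(b) and Rouch\'e's theorem, $f$ takes the value $\alpha$ in the disc.

So the backward orbit of $\alpha$ is infinite, and hence accumulates at every point of $J(f)$; see \cite{Ber93}. Thus an open set $G$ that meets $J(f)$ contains a point $\xi$ with $f^n(\xi)=\alpha$ for some $n$. Choose a disc $U\subseteq G$ centred at $\xi$ such that $\alpha\notin f^n(\partial U)$. Then $f^n(U)\setminus f^n(\partial U)$ is a neighbourhood of $\alpha$, so it contains a component of $I^+(f)$. By the first paragraph, so does $U$.
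\end{proof}

\end{document}
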